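# Transience and an invariance principle for the uniform rotor walk in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the rotor walk on $\mathbb Z^d$ with independent uniform initial rotors is transient for all sufficiently large $d$, for every cyclic order of the directions. Its range grows linearly and, after centering, it converges to a nondegenerate Brownian motion. The same holds for a broad class of locally Markov walks. No lattice symmetry is assumed, and the moves at revisited sites may be deterministic.

## 1. Introduction

Fix a cyclic order on $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$ and place an independent uniform arrow at each site of $\mathbb Z^d$. The *uniform rotor walk* repeatedly advances the arrow at its position and follows it. The model was introduced in [PDDK], where diffusive behaviour was predicted above dimension two. Whether it is recurrent for $d=2$ and transient for $d\ge3$ is a long-standing question (see [FGLP]). Kaiser, Levine and Sava-Huss pose it again in their paper on locally Markov walks [KLS, Section 5].

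**Previous results.** Bou-Rabee and Peres [BP] recently proved recurrence for clockwise rotors on $\mathbb Z^2$. To my knowledge, transience was not known for any $d$. The best lower bound on the range after $n$ steps was $cn^{d/(d+1)}$, which holds for every initial configuration [FLP].

Transience was known on regular trees of degree at least four [AH1], and on transient graphs when the arrows are drawn from the wired spanning forest [C]. Recurrent configurations exist on every $\mathbb Z^d$ [AH2]. An invariance principle for certain walks with local memory in a spanning forest environment is proved in [CGLL]. Elboim and Kozma [EK] proved transience and diffusivity of once-reinforced random walk for $d\ge 6$ and small reinforcement.

**The result.** A *stack* is a random sequence $\xi=(\xi(1),\xi(2),\dots)$ in $\mathcal E$. Place independent copies $\xi_x$ at the sites of $\mathbb Z^d$. The walk $X$ starts at $0$, and on its $k$-th visit to $x$ it steps to $x+\xi_x(k)$. We assume:

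- **(A1)** $\xi(1)$ is uniform on $\mathcal E$.
- **(A2)** $\mathbb P(\xi(2)=g\mid \xi(1)=g)\le1-\kappa$ for every $g\in\mathcal E$.
- **(A3)** For some $c>0$ and every $k$, with probability at least $1-c^{-1}e^{-ck}$ each direction occurs at least $ck$ times among $\xi(1),\dots,\xi(k)$. The constant $c$ may depend on $d$ and on the law of $\xi$.

**Theorem 1.** *For every $\kappa>0$ there is $d_0(\kappa)$ such that the following hold whenever $d\ge d_0(\kappa)$ and (A1)–(A3) are satisfied.*

*(a) Almost surely, $X$ visits every site finitely often.*

*(b) There are deterministic $v\in\mathbb R^d$ and $c_*>0$ such that $X_n/n\to v$ and $|\{X_0,\dots,X_n\}|/n\to c_*$ almost surely.*

*(c) The process $\big((X_{\lfloor nt\rfloor}-ntv)/\sqrt n\big)_{t\ge0}$ converges in law to a Brownian motion with positive definite covariance.*

The uniform rotor walk satisfies the assumptions with $\kappa=1$, for any cyclic order. If $\xi$ and $-\xi$ have the same law, then $v=0$. This is the case for the order $e_1,\dots,e_d,-e_1,\dots,-e_d$.

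The theorem also covers locally Markov walks with independent uniform initial states whose common local chain on $\mathcal E$ is irreducible, doubly stochastic, and has diagonal entries at most $1-\kappa$. These include the $p$-walks, with $\kappa=p$.

The threshold $d_0$ is very large, and the dimensions $3\le d<d_0$ remain open.

**Method.** We project to a fixed dimension $D$ and count time by the number of distinct projected points. We then show by induction that long stretches without a cut time are unlikely. Multiscale induction, relaxed times and approximate concatenation come from Elboim and Sly [ES]. The use of capacity to rule out dense regions comes from [EK].

The proof in [EK] uses lattice symmetry and the randomness of the walk on previously visited territory. Here the walk could be led deterministically back along its whole past. We exclude this by finding many *pinches*, where the past lies in a double cone. A walk that travels back past a pinch must stick out of the cone, and so gets a chance to escape.

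## 2. Cuts and knots

Lemma 6 produces an absolute integer $\theta$, whose value does not depend on the following choices. Set
$$\varepsilon=10^{-4}(\theta+11)^{-2},\qquad \gamma=\lceil300/\varepsilon\rceil,\qquad\beta=10^4\gamma,\qquad \alpha=D/30,$$
where $D\ge300\beta$ is fixed in Lemma 3. Until Section 7, the constants $c,C$ and the meaning of "large" depend only on $D$ and $\kappa$. Balls $B(y,r)$ and distances are Euclidean.

Define the linear map $\pi:\mathbb Z^d\to\mathbb Z^D$ by $\pi e_i=e_j$, where $j\equiv i \pmod D$. Put $Y=\pi X$.

The range of $Y$ is infinite. Indeed, by (A3), if one site is visited infinitely often then all are, so $X$ visits infinitely many sites. If infinitely many of them lie above $y$, then by (A1) the same holds for each neighbour of $y$.

Let $Z_0,Z_1,\dots$ be the distinct points of $Y$ in order of discovery, and let $\tau_n$ be the time at which $Z_n$ is discovered. We call $n$ an *index*. Put
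$$A_n=\{Z_0,\dots,Z_{n-1}\},\qquad\mathcal F_n=\sigma(X_{t\wedge\tau_n}:t\ge0).$$
Note that $|Z_n|\le n$. Write $X[a,b]$ for the path from time $\tau_a$ to time $\tau_b$, translated to start at $0$.

An index interval $[a,b]$ is **free** if $Y$ avoids $A_a$ during $[\tau_a,\tau_b]$. We then call $a$ a **cut** of $[0,b]$.

Given $\mathcal F_a$, the stacks that do not lie above $A_a$ are unexplored. So after $\tau_a$ the walk follows an independent copy of $X$ until its projection hits $A_a$. In particular,
$$\mathbb P\big([a,b]\text{ is free},\ X[a,b]\in E\mid\mathcal F_a\big)\le\mathbb P(X[0,b-a]\in E).\tag{1}$$

A **knot** is a free interval $[a,b]$, with $a<b$, such that no $[c,b]$ with $a<c<b$ is free. The cuts of $[0,b]$ divide it into knots. This has two consequences.

- If $b>a$ and $Y$ visits $A_a$ between $\tau_{b-1}$ and $\tau_b$, then some knot contains $[a,b]$.
- If no knot longer than $m$ contains $i$, then $[i,j]$ lies in a free interval of length at most $j-i+m$. Hence $Y$ has diameter at most $j-i+m$ during $[\tau_i,\tau_j]$.

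Let $f(n)=\mathbb P([0,n]\text{ is a knot})$. The induction hypothesis is
$$\mathrm H(N):\qquad f(n)\le n^{-\beta}\quad\text{for }1\le n\le N.$$

**Proposition 2.** *For large $d$ and large $n$, $\mathrm H(n-1)$ implies $\mathrm H(n)$.*

**Lemma 3.** *One can choose $D$ so that, for each fixed $N$, $\mathrm H(N)$ holds for all sufficiently large $d$, uniformly in the stack law.*

*Proof.* Let $f_0$ be the analogue of $f$ for simple random walk on $\mathbb Z^D$. Take $D$ to be a multiple of $D_1=4\beta+10$, so that this walk projects to a simple random walk $S$ on $\mathbb Z^{D_1}$. If $S[0,t)\cap S[t,\infty)=\emptyset$ for some time $1\le t<n$, then $[0,n]$ is not a knot.

Let $h=\lfloor\sqrt n\rfloor$. The events $S[t-h,t)\cap S[t,t+h]=\emptyset$, for $t=h,3h,\dots$, are independent. Their probabilities are bounded below because $D_1\ge5$ [ET]. The probability that $S_i=S_j$ for some $i\le n$ and $j\ge i+h$ is at most $Cnh^{1-D_1/2}$. Thus $f_0(n)\le Cn^{-\beta-1}$, with $C$ independent of $D$.

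For $n\ge2$, $f_0(n)$ is also at most the return probability $p_D$, which tends to $0$ as $D\to\infty$. Fix $D$ so that $p_D\le1/2$ and $f_0(n)\le n^{-\beta}/2$ for all $n\ge2$.

The walk $X$ is a simple random walk until its first self-intersection. Hence any fixed number of steps of $Y$ converges in total variation to simple random walk on $\mathbb Z^D$ as $d\to\infty$, uniformly in the stack law. So $f(n)\to f_0(n)$ for each $n$. ∎

**Proof of Theorem 1(a).** Proposition 2 and Lemma 3 give $\sum_n f(n)<\infty$. A return of $Y$ to $0$ between $\tau_{n-1}$ and $\tau_n$ makes $[0,n]$ a knot. By Borel–Cantelli, the origin is visited finitely often. By (A3), so is every site. ∎

Sections 3–6 prove Proposition 2. In them we assume $\mathrm H(N)$, with $N$ and $d$ large, and consider only knots inside $[0,N]$. By (1), for any interval $I$ of indices,
$$\mathbb P(\text{a knot longer than }m\text{ meets }I)\le C|I|m^{2-\beta}.\tag{2}$$

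## 3. Forgetting the past

**Lemma 4.** *Let $\ell$ be large and $s+2\ell\le N$. One can couple $X$ with a copy $X'$, independent of $\mathcal F_s$, so that the following holds with probability at least $1-\ell^{-\beta/20}$. There are $a\in[s,s+\ell]$ and $a'\in[0,\ell]$ such that:*

- *$Y$ stays within $2\ell$ of $Z_s$ during $[\tau_s,\tau_a]$;*
- *$X[a,a+j]=X'[a',a'+j]$ for $j=N-s-\ell$, and both intervals are free.*

*Suppose also that $s,t\le N/3$ and $\ell=\lceil t^{1/100}\rceil$. Then, with probability at least $1-t^{-4\gamma}$, the above holds, no knot longer than $\ell$ meets $[s,s+2t]$ for $X$ or $[0,2t]$ for $X'$, and*
$$\max_{j\le t}|Z_{s+j}-Z_s-Z'_j|\le5\ell.\tag{3}$$

*Proof.* Let $m=\lfloor\ell^{1/13}\rfloor$. Call $a$ *relaxed* if $\mathbb P([a,a+m]\text{ is free}\mid\mathcal F_a)\ge3/4$. We first show that a set $I\subset[0,N-m]$ of $m^{11}$ consecutive indices contains a relaxed index, except with probability $Cm^{13-\beta}$.

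By (2), we may assume that no knot longer than $m$ meets $I$. For $2\le k\le m$, let $M=\lceil m^{11}k^{-10}\rceil$. By (1), the probability that $M$ nonoverlapping knots of length $k$ meet $I$ is at most
$$(2m^{11}k^{-\beta})^M/M!\le(2ek^{10-\beta})^M\le e^{-m}.$$
Outside these events, at most $m^{11}\sum_{k\ge2}k^{-9}<|I|/100$ indices of $I$ fail to be cuts of $[0,\max I+m]$. So $[a,a+m]$ is free for at least $99\%$ of the indices $a\in I$. Apply Azuma's inequality in each residue class modulo $m$. It shows that the probability that this happens with no relaxed index in $I$ is at most $me^{-cm^{10}}$. This proves the claim.

To build the coupling, run $X$ to index $s$ and start $X'$ at index $0$. Advance each walk separately to its next relaxed index. Then begin a *round*: both walks follow the same fresh copy until one of them hits its own projected past from before the round. When the round ends, advance each to its next relaxed index and repeat. If $X$ passes index $s+\ell$ between rounds, or $X'$ passes index $\ell$, let both continue independently.

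Each step has its correct conditional law given the joint past. So $X'$ is a copy of $X$ independent of $\mathcal F_s$.

Each round lasts for at least $m$ discoveries with conditional probability at least $1/2$. Outside probability $2^{-m}+C\ell m^{13-\beta}$, such a round starts within $m(m^{11}+m)\le\ell$ indices. If it ends before either walk reaches index $N$, then a knot longer than $m$ contains one of its starting indices. Now (2) gives the first assertion. The second follows from (2) and the diameter bound in Section 2. ∎

Applying Lemma 4 to $X$, then to $X'$, and so on, couples consecutive stretches of the walk with independent copies. The errors and the failure probabilities add.

**Lemma 5.** *There are $\mu\in\mathbb R^D$ and a covariance matrix $\Sigma$, with eigenvalues in $[\frac1{2D},\frac3D]$, such that the following hold.*

*(a) For $t\le N/6$, the Prokhorov distance between $\big((Z_{\lfloor st\rfloor}-st\mu)/\sqrt t\big)_{s\in[0,1]}$ and Brownian motion with covariance $\Sigma$ tends to $0$ as $t\to\infty$. This is uniform in $d$, $N$ and the stack law.*

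*(b) If $i<j\le N/6$ and $t=j-i$ is large, there is a deterministic set $H_{ij}$ such that $\Delta=Z_j-Z_i$ satisfies*
$$\mathbb P(\Delta\in H_{ij})\le t^{-\gamma},\qquad\sup_y\mathbb P(\Delta\notin H_{ij},\ |\Delta-y|\le t^{1/3})\le t^{-\alpha}.$$

*Proof.* We use an elementary fact. If $0<p<1$, then on any initial interval of integers,
$$|g(a+b)-g(a)-g(b)|\le C(a+b)^p\quad\Longrightarrow\quad g(t)=\lambda t+O(t^p)\ \text{ for some }\lambda.\tag{4}$$
To see this, compare successive values of $g(2^i)/2^i$ and expand $t$ in binary.

For $s\le t$, the left side of (3) has $L^4$ norm at most $Ct^{0.02}$. We use this weaker exponent so that the proof also applies in Section 7. By (4), $\mathbb EZ_t=t\mu+O(t^{0.02})$ for some $\mu$.

Let $\sigma_t$ and $b_t$ be the centered $L^2$ and $L^4$ norms of a coordinate of $Z_t$. Let $M_t=\|\max_{j\le t}|Z_j-j\mu|\|_4$. Along powers of two, (3) gives successively
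$$\sigma_{2t}\le\sqrt2\,\sigma_t+Ct^{0.02},\qquad b_{2t}\le2^{1/4}b_t+C\sqrt t,\qquad M_{2t}\le2^{1/4}M_t+C\sqrt t.$$
Each recursion gives a bound $C\sqrt t$, which is used in the next. By monotonicity, $M_t\le C\sqrt t$ for all $t\le N/6$. Applying (4) again gives $\operatorname{Cov}Z_t=t\Sigma+O(t^{0.52})$ for some $\Sigma$.

For simple random walk, $\operatorname{Cov}Z_t=(\mathbb E\tau_t/D)I$. Counting last visits before $\tau_t$ gives $t\le\mathbb E\tau_t\le t/(1-p_D)\le2t$. Fixing a large $t$ and then taking $d$ large gives the bounds on $\Sigma$.

Now split an interval of length $t$ into about $t^{0.1}$ nearly equal pieces. Outside probability $t^{-3\gamma}$, the discoveries in this interval are within $t^{0.2}$ of a concatenation of independent copies. The fourth moment bound gives Lyapunov's condition and makes the centered oscillations within pieces negligible. Donsker's theorem for triangular arrays gives (a).

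For (b), let $V$ be the sum of the independent increments. Esseen's inequality [E] states that
$$\sup_y\mathbb P(|V-y|\le\lambda)\le C\lambda^D\int_{|\omega|\le1/\lambda}\big|\mathbb Ee^{i\langle\omega,V\rangle}\big|\,d\omega.$$
Take $\lambda$ to be a large constant times $t^{0.45}$. Taylor expansion of each factor bounds the integrand by $e^{-ct|\omega|^2}$. So the right side is at most $Ct^{-D/20}$.

Tile space by cubes $Q$ of side $t^{1/3}$. The probability that $\Delta\in Q$ and the coupling succeeds is at most $q=Ct^{-D/20}$. Let $H_{ij}$ be the union of the cubes with $\mathbb P(\Delta\in Q)>2q$. At least half the mass of each such cube comes from failure of the coupling, so $\mathbb P(\Delta\in H_{ij})\le2t^{-3\gamma}$. The second bound follows because a ball of radius $t^{1/3}$ meets at most $C$ cubes. ∎

## 4. Pinches

Choose a unit vector $\nu$ with $\mu\in\mathbb R\nu$, and let $\Pi$ be the orthogonal projection onto $\nu^\perp$. Relabel the coordinates so that $|\nu_D|$ is maximal. Put $u_i=e_i-(\nu_i/\nu_D)e_D$ for $i=1,2$.

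We use the following *depth functions* $\psi$, each with a distinguished lattice direction $e$:

- $\psi_0(y)=\langle y,u_1\rangle-2|\langle y,u_2\rangle|$, with $e=e_1$;
- $\psi_\pm(y)=\pm\langle y,u_2\rangle-2|\langle y,u_1\rangle|$, with $e=\pm e_2$;
- $\psi_u(y)=\langle y,u\rangle-|\Pi y|/D$ for a unit vector $u\perp\nu$, with $e$ maximizing $\langle e,u\rangle$.

Each is positively homogeneous, superadditive, $5$-Lipschitz, and invariant under translation along $\nu$. Each satisfies $2/D\le\psi(e)\le1$, and $\psi(w)\ge1/2$ for some unit vector $w$.

A path $(x_s)_{0\le s\le T}$ with projection $(y_s)$ is a **pinch** for $\psi$, with center $z=y_\sigma$, if:

- **(P1)** $\psi\big(\operatorname{sign}(s-\sigma)(y_s-z)\big)\ge\psi(e)|y_s-z|^{1/3}$ for all $s$.
- **(P2)** $y_{\sigma\pm1}=z\pm e$, and $|y_s-z|>1$ whenever $|s-\sigma|>1$.
- **(P3)** With $g_\pm=x_{\sigma\pm1}-x_\sigma$, we have $\mathbb P(\xi(2)\notin\{g_+,g_-\}\mid\xi(1)=g_+)\ge\kappa/2$.

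Its *depth* is $\min\{\psi(z-y_0),\psi(y_T-z)\}$. It is an *$R$-pinch* if its depth is at least $R$ and $|\Pi(y_s-z)|\le\Lambda R$ for all $s$. The constant $\Lambda=\Lambda(D)\ge D$ is chosen below.

**Lemma 6.** *There is an absolute integer $\theta$ such that the following hold for every depth function and every large power of two $R$ with $R^3\le N$.*

*(a) For some $t\le DR^2$, the path $X[0,t]$ is an $R$-pinch with probability at least $R^{-\theta}$.*

*(b) For some $j\le DR^2$, with probability at least $R^{-\theta-3}$,*
$$\psi(Z_j)\ge R,\qquad\text{and}\qquad\psi(Y_s)\ge2/D,\quad|\Pi Y_s|\le\Lambda R\quad\text{for }0<s\le\tau_j.$$

*Proof.* Call a path an *arm* if $\psi(y_s-y_0)\ge-R/4$ and $|\Pi(y_s-y_0)|\le(\Lambda-1)R$ throughout, and $\psi(y_T-y_0)\ge2R$. Define a *reversed arm* in the same way, using $y_T-y_s$ in place of $y_s-y_0$.

Let $B$ be a Brownian motion on $[0,1]$ with covariance $\eta D\Sigma$. Then $\mathbb E\sup_s|\psi(B_s)|$ is at most an absolute constant times $\sqrt\eta$. Choose an absolute $\eta<1$, and then $\Lambda(D)$, so that with probability at least $1/2$,
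$$\psi(B_s)>-1/8\quad\text{and}\quad|B_s|<\Lambda-7\quad\text{for all }s.$$
Shift this event by the path $s\mapsto5sw$, whose squared Cameron–Martin norm is at most $50/\eta$. By Cauchy–Schwarz, the shifted event has probability at least $\frac14e^{-50/\eta}$.

Put $h=\lfloor\eta DR^2\rfloor$. By superadditivity and Lemma 5(a), $X[0,h]$ is an arm with probability at least an **absolute** constant $c_0>0$, for large $R$. The same holds for reversed arms, and for $h$ steps of simple random walk. Set $\theta=3+\lceil2\log_2(1/c_0)\rceil$.

Concatenate a reversed arm, an $R$-pinch and an arm, each with at most $DR^2$ discoveries. At points of the arms, the left side of (P1) is at least $3R/4$ and the right side is $O(R^{2/3})$. The endpoints have depth at least $3R$, and $|\Pi(y_s-z)|\le(2\Lambda-1)R$. So the result is a $2R$-pinch, with room for errors of size $o(R)$ on the arms and near the junctions.

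*Starting the recursion.* Consider simple random walk on $\mathbb Z^D$, ignoring (P3). A straight path in direction $e$ supplies a pinch at one fixed large scale. Repeated concatenation gives an $R$-pinch of at most $DR^2$ steps with probability at least $cR^{3-\theta}$. Stop it when $\psi(y_s-z)$ first reaches $R$, so that it ends at a discovery. By pigeonhole, some index $t\le DR^2$ gives probability at least $2R^{-\theta}$, for large $R$.

Fix one such scale $R_1$. By (A2), for each $g_+$ at most one $g_-$ violates (P3). Hence the probability of a violation within a bounded number of steps of $X$ tends to $0$ as $d\to\infty$. The convergence in Lemma 3 now gives (a) for $X$ at scale $R_1$.

*The recursion.* Suppose (a) holds for $R$ and $t$. Use Lemma 4 twice to couple $X[0,2h+t]$ with independent pieces of lengths $h,t,h$. Here $\ell=O(R^{0.02})$. The middle piece is reproduced exactly, except for at most $\ell$ initial discoveries. These are far from the center of an $R$-pinch. All other errors are $O(\ell)$. Therefore $X[0,2h+t]$ is a $2R$-pinch with probability at least
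$$c_0^2R^{-\theta}-R^{-\gamma}\ge(2R)^{-\theta}.$$
This proves (a).

Since $\psi(y)+\psi(-y)\le0$, the center of a pinch $X[0,t]$ is a point $Z_c$ with $[c,t]$ free. Pigeonhole over $c$ and apply (1) to obtain (b). ∎

## 5. Many points of a set can escape it

Given an integer $L$, define
$$\operatorname{Es}_A(x)=\mathbb P(x+Y_s\notin A\text{ for }0<s\le\tau_L).$$

**Lemma 7.** *Let $L$ be large with $L^2\le N$. Let $S\subset A\subset\mathbb Z^D$ with $|A|\le2L^{1/\varepsilon}$. Then at least $|S|/L^3$ points $x\in A$ within distance $L^2$ of $S$ satisfy $\operatorname{Es}_A(x)\ge1/L$.*

*Proof.* Put $r=\lfloor L^{1/(2D)}\rfloor$ and $T=r^\gamma$. Then $T\le L^{1/10}$ and $T^{\alpha-1}\ge L^{3/\varepsilon}$. For a finite set $U$, define
$$\rho_U(y)=\operatorname{dist}(\Pi y,\Pi U),\qquad\varphi_U(z)=\mathbb P(\rho_U(z+Z_j)>2r\text{ for }0\le j\le2L).$$

**Step 1: from nearby escape to escape from $U$.** We claim that
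$$x'\in U,\quad|\Pi(z-x')|\le\min\{4r,\rho_U(z)+1/D\},\quad\varphi_U(z)\ge\tfrac1{8T}\quad\Longrightarrow\quad\operatorname{Es}_U(x')\ge\tfrac1L.\tag{5}$$

Let $\rho=|\Pi(z-x')|$, so that $\rho>2r$. Let $u=\Pi(z-x')/\rho$. If $|\Pi y|\le\rho/D$, expanding the square gives
$$|\Pi(x'+y-z)|\le\rho-\psi_u(y).$$
Apply Lemma 6(b) to $\psi_u$, with $r<\Lambda DR\le2r$. On its event, the walk from $x'$ avoids $U$ at positive times up to index $j$. It ends at $\Pi$-distance at most $\rho-R$ from $z$.

Continue from this endpoint with an independent copy, for $r^2$ discoveries. By Lemma 5(a), with probability at least $c$ its $\Pi$-image stays within $R/4$ of the segment leading to $\Pi z$, and ends within $R/4$ of $\Pi z$. By Lemma 4, the actual walk therefore has probability at least $cr^{-\theta-3}$ of avoiding $U$ until index $j+r^2$ and ending within $\Pi$-distance $r/2$ of $z$.

Apply Lemma 4 again at that index, with the same $\ell=\lceil r^{1/50}\rceil$. If the coupling succeeds, the walk then stays within $\Pi$-distance $r$ of the new copy started at $z$. Hence
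$$\operatorname{Es}_U(x')\ge cr^{-\theta-3}/(8T)-r^{-8\gamma}\ge r^{-3\gamma}\ge1/L.$$

**Step 2: a last exit decomposition.** Fix $x\in S$. Put $U_i=A\cap B(x,2Li)$ and $\rho_i=\min(\rho_{U_i},4r)$. The functions $\rho_i$ decrease with $i$. By telescoping, some $i<\sqrt L$ satisfies
$$\sum_{c=1}^{2T}\mathbb E(\rho_i-\rho_{i+1})(x+Z_c)\le8rT/\lfloor\sqrt L\rfloor=o(1).$$
Let $U=U_{i+1}$. The following three events hold with probability $1-o(1)$:

1. $\rho_i\le\rho_{i+1}+1/D$ at each point $x+Z_c$ with $1\le c\le2T$.
2. No knot longer than $r$ meets $[0,T]$.
3. $\rho_U(x+Z_j)>2r$ for $T\le j\le3L$.

The first follows from Markov's inequality and the second from (2). For the third, cover $\{\rho_U\le2r\}\cap B(x,3L)$ by $C|A|L$ balls of radius $3r$. Lemma 5(b) bounds the failure probability by $\sum_{j\ge T}(j^{-\gamma}+C|A|Lj^{-\alpha})=o(1)$.

Call $z$ *admissible* if $2r<\rho_U(z)\le3r$ and $\rho_i(z)\le\rho_U(z)+1/D$. On the three events, take the last $j\le3L$ with $\rho_U(x+Z_j)\le2r$. Let $c$ be the first cut of $[0,3L]$ with $c>j$. Then $c\le2T$, the point $x+Z_c$ is admissible, and the rest of the path has $\rho_U>2r$. By (1),
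$$\tfrac12\le\sum_{c=1}^{2T}\mathbb E\big[\varphi_U(x+Z_c);\ x+Z_c\text{ is admissible}\big].\tag{6}$$

Let $A^*$ be the set of points counted in the lemma. Let $G$ be the set of $z\in\mathbb Z^D$ for which some $x'\in A^*$ satisfies $|\Pi(z-x')|\le4r$ and $|z-x'|\le3L^{3/2}$. Then
$$|G|\le Cr^DL^{3/2}|A^*|\le CL^2|A^*|.$$

Suppose $z\in B(x,2T)$ is admissible and $\varphi_U(z)\ge1/(8T)$. Then (5) applies to some $x'\in U_i$. The set $A\setminus U$ is at distance more than $L$ from $x'$, so $\operatorname{Es}_A(x')=\operatorname{Es}_U(x')$. Hence $x'\in A^*$ and $z\in G$.

Thus (6) gives $\sum_{c=1}^{2T}\mathbb P(x+Z_c\in G)\ge1/4$. Summing over $x\in S$ gives $|S|/4\le2T|G|\le CTL^2|A^*|$, which proves the lemma. ∎

## 6. Proof of Proposition 2

Let $N=n-1$. Set
$$L=\lceil n^\varepsilon\rceil,\qquad K=L^{\theta+11},\qquad J=R^{\theta+4},$$
where $R$ is the power of two in $[K^{50},2K^{50})$. The choice of $\varepsilon$ gives $J\le n^{1/100}$.

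We split the walk into boundedly many runs, separated by gaps. We show that the gaps are small, so that some run is long. The walk is then unlikely to return to anything it visited before the middle of that run.

### Step 1: runs

Call $X[0,t]$, for $t\le n/10$, *regular* if:

- **(R1)** $Z_j-Z_i\notin H_{ij}$ and $|Z_j-Z_i|>(j-i)^{1/3}$ whenever $i+L\le j\le t$.
- **(R2)** No knot in $[0,t]$ is longer than $L$.
- **(R3)** Each $X[i,i+J]$ with $i+J\le t$ contains a $\psi_0$-pinch of depth at least $R/2$ as a subpath.

Regularity fails with probability at most $n^{-5}$. For (R1) and (R2), this follows from Lemma 5(b) and (2).

For (R3), take $R^{\theta+1}$ consecutive windows of length $2DR^2$ inside $[i,i+J]$. At the start of each, apply Lemma 4 with $\ell=\lceil\sqrt R\rceil$. The independent copy begins with an $R$-pinch with probability at least $R^{-\theta}$. Removing at most $\ell$ initial discoveries leaves depth at least $R/2$. So all the windows fail with probability at most $e^{-R}+R^{\theta+1-\beta/40}\le n^{-10}$.

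Call $[s,t]$ a **run** if $t-s\le n/10$, the interval is free, $X[s,t]$ is regular, and
$$\operatorname{dist}(Z_j,A_s)>(j-s)^{1/3}\qquad\text{for }s+L\le j\le t.\tag{7}$$
Initial segments of runs are runs, and so is every free interval shorter than $L$.

Put $s_1=0$. Given $s_i$, let $t_i\le n$ be maximal such that $[s_i,t_i]$ is a run. Let $s_{i+1}$ be the first $s\in(t_i,n-L]$ for which $[s,s+L]$ is free. Stop if there is none. Say that run $i$ *breaks* if $t_i<n$ and $t_i-s_i<\lfloor n/10\rfloor$.

Given $\mathcal F_s$, a fresh copy started at $Z_s$ violates (7) with probability at most $\sum_{j\ge L}(j^{-\gamma}+nj^{-\alpha})$. Suppose it is regular, satisfies (7), and avoids $A_s$ for its first $L$ discoveries. Then the walk follows it for a run of length $\lfloor n/10\rfloor$.

Consequently, for $L\le t+1-s\le n/10$, the event
$$\{[s,s+L]\text{ is free},\ [s,t]\text{ is a run},\ [s,t+1]\text{ is not a run}\}$$
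has conditional probability at most $n^{-4}$ given $\mathcal F_s$. It belongs to $\mathcal F_{t+1}$. Summing over endpoints, $\beta$ breaks have probability at most $n^{-2\beta}$. We may therefore assume that **there are at most $k=\beta+10$ runs**.

Put $A=A_{n+1}$. The points $Z_a\in A$ whose indices lie in none of these runs are *gap points*. The portions of $Y$ between consecutive runs, and from the last run until $\tau_n$, are *gap paths*.

### Step 2: few gap points are exposed

Call $x\in A$ *exposed* if $\operatorname{Es}_A(x)\ge L^{-\theta-4}$. If $Z_a$ is exposed, then
$$q_a:=\mathbb P([a,a+L]\text{ is free}\mid\mathcal F_a)\ge L^{-\theta-4}.$$
Fix a starting index and a residue class modulo $L$. Consider the first $L^{\theta+5}$ subsequent indices $a$ in this class with $q_a\ge L^{-\theta-4}$. The probability that they exist and none has $[a,a+L]$ free is at most $e^{-L}$.

No gap index $a\le n-L$ has $[a,a+L]$ free. Outside probability $2nLe^{-L}$, we therefore have
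$$\#\{\text{exposed gap points}\}\le kL^{\theta+6}+L\le L^{\theta+7}.\tag{8}$$
By Lemma 7, at most $L^{\theta+10}$ gap points are farther than $L^2$ from all runs. Since $A$ is connected,
$$\text{every point of }A\text{ is within distance }K\text{ of a run.}\tag{9}$$

### Step 3: pinches are hard to retrace

In a run $[s,t]$, select by a fixed rule one pinch as in (R3) from each block $[s+2iJ,s+(2i+1)J]\subset[s,t]$. Let $z$ be the center of one of them.

Every visit of the run to $B(z,K^{16})$ occurs during that pinch. Indeed, any other time in the run is separated from the central time by a stretch of diameter at least $R/10$, hence by at least $R/11$ discoveries. By (R1) and (R2), the distance from $z$ at that time exceeds $(R/11)^{1/3}-2L-2>K^{16}$.

In particular, $z=Z_c$ is discovered at the central time. Define
$$h_i(y)=\langle y-z,u_i\rangle,\qquad F=|h_2|-|h_1|.$$
Every point $Z_j$ of the run in $B(z,K^{16})$ satisfies
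$$\operatorname{sign}(j-c)\,h_1(Z_j)\ge|Z_j-z|^{1/3},\qquad F(Z_j)\le-|Z_j-z|^{1/3}.\tag{10}$$

Let $Q(z)$ consist of the points $z\pm e_1+e_3$ and the neighbours of $z$ other than $z\pm e_1$. These points have $F\ge-1$. By (P1) and (P2), none belongs to the run.

Call $z$ *guarded* if it is never revisited, or if $Y$ has visited $Q(z)$ by two steps after the first revisit. We show that guarded centers are frequent.

Condition on $\mathcal F_t$. Each point of the triple $\{z,z\pm e_1\}$ has been visited exactly once. Let $x$ be the visited site above $z$. For each selected center, reserve an independent stack, to be assigned to the first new site visited above its triple. This does not change the law of the walk. Consider two events:

- The second arrow at $x$ points to neither its predecessor nor its successor on the run.
- The first arrow of the reserved stack projects to $e_3$.

By (P3) and (A1), both occur with conditional probability at least $\kappa/(8D)$, independently for different centers.

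Together they imply that $z$ is guarded. If the first revisit to $z$ is at a site other than $x$, the reserved stack has been assigned by that time. If it is at $x$, the next step enters either $Q(z)$ or a site above the triple that was unvisited at time $\tau_t$. In the latter case the reserved stack has again been assigned. The step after its assignment enters $Q(z)$.

A union bound over $s$, $t$ and the position in the run now applies. Outside probability $Cn^3e^{-cL}$, **any $L$ consecutive selected centers of any run include a guarded one**.

### Step 4: every gap path has diameter at most $J^3$

This step is deterministic. Suppose a gap path has larger diameter. The at most $k$ balls $B(Z_{s_i},K^{52})$ exclude at most $k$ short intervals of distances from its starting point. So it contains a subpath $\Gamma$ that avoids these balls and has endpoints at least $J^2$ apart.

For $y\in\Gamma$, the ball $B(y,K^{17})$ meets only one run. Otherwise (7) would put $y$ within $9K^{51}$ of the start of the later run. By (9), it follows that $\Gamma$ stays within $K$ of a single run.

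Assign to each $y\in\Gamma$ an index $j(y)$ of this run with $|y-Z_{j(y)}|\le K$. By (R1), consecutive values differ by at most $K^4$. By (R2), the values at the endpoints differ by at least $J^2/2$.

Hence at least $J/(6L)$ guarded centers $z=Z_c$ have $c$ between these endpoint values and more than $K^{12}$ from both. By (R1), these centers are more than $2K^4$ apart. We find an exposed gap point within $K^4$ of each, which contradicts (8).

Fix such a center. Along some portion of $\Gamma$, the value $j(y)-c$ crosses $[-K^{12},K^{12}]$ while staying in $[-2K^{12},2K^{12}]$. This portion lies in $B(z,K^{13})$. In particular, no other run meets $B(z,K^{16})$.

By (R1) and (10), $h_1$ has opposite signs at the ends of this portion, with absolute values at least $K^{4/3}-2K$. A lattice step changes $h_1$ by at most $1$. So the portion contains a point with $|h_1|\le1/2$, and hence with $F\ge-1/2$. By (10), this is a gap point or $z$ itself. In the second case, guardedness supplies a gap point in $Q(z)$.

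Let $y^*$ maximize $F$ among the gap points of $B(z,K^{15})$. We have shown that $F(y^*)\ge-1$. Since $F$ is $3$-Lipschitz, (9) and (10) give
$$|y^*-z|\le(3K+1)^3+K\le K^4.$$

Choose the sign so that $\pm h_2(y^*)\ge0$. If $|w|\le L$ and $\psi_\pm(w)>0$, then
$$F(y^*+w)>F(y^*)\ge-1\qquad\text{and}\qquad h_2(y^*+w)\ne0.$$
So $y^*+w$ is not a gap point, by maximality. It is not $z$, and by (10) it is not another run point. Thus $y^*+w\notin A$.

Apply Lemma 6(b) to $\psi_\pm$ at a scale in $[5L,10L)$. The index $j$ there is at least $L$, since $\psi_\pm$ is $5$-Lipschitz. We obtain $\operatorname{Es}_A(y^*)\ge L^{-\theta-4}$, as required.

### Step 5: conclusion

By (R1) and Step 4, at most $CJ^9$ run points are within $L^2$ of a gap point. Apply Lemma 7 with $S$ the set of all gap points. Together with (8), it gives
$$|S|\le L^3(L^{\theta+7}+CJ^9)\le n/2.$$
So some run $[s,t]$ has length at least $n/(3k)$. By (R2), there is a cut $c$ of $[0,t]$ within $L$ of its midpoint.

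If $[0,n]$ is a knot, then $Y$ visits some $Z_i$ with $i<c$ between $\tau_t$ and $\tau_n$. Runs are free, so this visit occurs in a gap path. Therefore
$$\Big|Z_t-Z_i+\sum_l(Z_{t_l}-Z_{s_l})\Big|\le kJ^3,\tag{11}$$
where the sum is over the runs after $[s,t]$ that precede this visit.

Fix $i$ and all these endpoints. There are at most $n^{2k+2}$ choices. By repeated use of (1), we may bound the probability by replacing $X[s,t]$ and the later runs with independent copies, independent of $\mathcal F_s$.

Let $i'=\max(i,s)$, so that $t-i'\ge n/(7k)$. Then (11) places $Z_t-Z_{i'}$ within $kJ^3\le(t-i')^{1/3}$ of a point independent of it. By (R1), this increment lies outside $H_{i'-s,\,t-s}$. Lemma 5(b) bounds the probability by $Cn^{-\alpha}$.

Adding the exceptional probabilities gives
$$f(n)\le n^{-2\beta}+Cn^3e^{-cL}+Cn^{2k+2-\alpha}\le n^{-\beta}.\qquad∎$$

## 7. Returning to the original time

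We now know $\mathrm H(N)$ for every $N$. From here on, constants may depend on $d$ and the stack law, unless stated otherwise.

**Lemma 8.** *The probability $\mathbb P(\tau_m>m^2)$ decays faster than every power of $m$. Consequently, $\|\tau_m\|_p\le C_pm^2$ for all finite $p$.*

*Proof.* Let $\rho=\lceil\sqrt{\log m}\rceil$. Call a set *sparse* if it has at most $L^{14}$ points in $B(y,L)$, for every $y\in\mathbb Z^D$ and integer $L\ge\rho$. We first show that $A_{m+1}$ is very likely to be sparse.

Fix $y$ and $L\ge\rho$. Call an index $a$ a *launch* if $A_a$ is sparse, $Z_a\in B(y,2L^2)$, and $\mathbb P([a,a+L]\text{ is free}\mid\mathcal F_a)\ge1/L$.

Start a fresh copy at a launch. By Lemma 5(b), it hits $A_a$ at an index beyond $L$, or discovers a point of $B(y,2L^2)$ at an index at least $L^7$, with probability at most
$$\sum_{j>L}2(j^{-\gamma}+j^{14-\alpha})\le1/(2L).$$
So, with conditional probability at least $1/(2L)$, there is no launch from index $a+L^7$ onward. The probability of $L^{11}$ launches is therefore at most $(1-1/(2L))^{L^4-1}\le e^{-L^3/3}$.

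Suppose $A_{m+1}$ is not sparse. Take the first $b$ for which $A_{b+1}$ is not sparse, and let $B(y,L)$ witness this. Apply Lemma 7 to
$$A_{b+1}\cap B(y,L)\ \subset\ A_{b+1}\cap B(y,2L^2).$$
The larger set has at most $(2L^2)^{14}+1\le L^{1/\varepsilon}$ points. The lemma gives at least $L^{11}$ points of $B(y,L+L^2)$ with escape probability at least $1/L$. Their indices are launches. Hence
$$\mathbb P(A_{m+1}\text{ is not sparse})\le\sum_{L\ge\rho}C(m+L)^De^{-L^3/3},$$
which decays faster than every power of $m$.

Since $D>14$, a sparse set contains no full ball of radius $\rho$. So each of its points is within graph distance $D\rho$ of its complement.

Let $n(y)$ be the number of sites above $y$ visited by time $\tau_m$. Let $u(x)$ be the number of visits to $x$ by that time. The first arrows at successive new sites above $y$ are independent and uniform. Equal arrows at distinct sites lead to distinct sites. Chernoff's bound and (A3) therefore give, outside a superpolynomially small probability,
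$$n(y)\le Cn(y')+2\log^2m,\qquad u(x)\le Cu(x')+2\log^2m,$$
for all neighbours $y,y'$ with $|y|\le m$ and all neighbours $x,x'$ with $|x|\le m^2$.

Iterate the first inequality along a shortest path to the complement of $A_{m+1}$. This gives $n(y)\le C^\rho\log^2m=m^{o(1)}$. So $X$ has visited at most $m^{1+o(1)}$ sites, all within $B(0,m^2)$. Iterating the second inequality along a lift of the same path gives $u(x)\le m^{o(1)}$. Thus $\tau_m\le m^{1+o(1)}$.

The moment bound follows because $\mathbb P(\tau_m>j^2)\le\mathbb P(\tau_j>j^2)$ for $j\ge m$. ∎

**Proof of Theorem 1(b) and (c).** Let $V_j$ be the number of sites visited before time $\tau_j$, and put $W_j=(X_{\tau_j},\tau_j,V_j)$. The increment of $W$ over a free interval is determined by the corresponding piece of $X$.

In the coupling of Lemma 4, $W_{s+j}-W_s-W'_j$ is therefore a signed sum of at most three increments, each over at most $\ell$ indices. Each of these intervals lies in a free interval of length at most $2\ell$. By Lemma 8 and (1), for $s\le t$,
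$$\max_{j\le t}|W_{s+j}-W_s-W'_j|\le Ct^{0.02}$$
outside probability $Ct^{-4\gamma}$. The same bound holds in $L^4$, by the moment bound in Lemma 8.

The proof of Lemma 5(a), apart from the eigenvalue bounds, now applies to $W$ with $N=\infty$. It gives a mean rate $\bar w=(w_X,w_\tau,w_V)$, an asymptotic covariance, an invariance principle, and the bound
$$\Big\|\max_{j\le t}|W_j-j\bar w|\Big\|_4\le C\sqrt t.$$
Borel–Cantelli along powers of two gives $W_j/j\to\bar w$ almost surely. Since $w_\tau\ge w_V\ge1$ and $\tau_{j+1}/\tau_j\to1$, part (b) follows with $v=w_X/w_\tau$ and $c_*=w_V/w_\tau$.

The process $U_j=X_{\tau_j}-v\tau_j$ satisfies a centered invariance principle with covariance $\Gamma_0=\lim_t\operatorname{Cov}(U_t)/t$. Continuity of the limit for $\tau$ gives $\max_{j\le n}(\tau_{j+1}-\tau_j)=o(\sqrt n)$ in probability. A time change now gives the convergence in (c), with covariance $\Gamma_0/w_\tau$.

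It remains to show that $\Gamma_0$ is positive definite. For a lattice direction $e$ of $\mathbb Z^D$, call $[a,a+2]$ an *$e$-slot* of $[0,t]$ if both endpoints are cuts and $Z_{a+1}-Z_a=e$. Let $g_e(t)$ be the expected number of $e$-slots.

The coupling in Lemma 4 matches cuts apart from $O(\ell)$ indices. So $g_e$ satisfies (4) with $p=0.02$ and a constant independent of $d$. For simple random walk, the bound on $f_0$ and symmetry give $g_e(t)\ge(t-1)/(4D)$. Fixing a large $t$ and then taking $d$ large shows that $\lim_tg_e(t)/t>0$ for every $e$.

Choose a parity of $a$ that carries at least half of $g_e(t)$. Condition on $Z_0,\dots,Z_t$, on the cuts of this parity, and on all steps outside the $e$-slots of this parity. Path probabilities factor at cuts. Hence the pieces in these slots are conditionally independent, and each has the law of $X[0,2]$ given $(Z_1,Z_2)$.

Suppose $w^{\mathsf T}\Gamma_0w=0$. There are only finitely many possible pairs $(Z_1,Z_2)$. So, for each $e$, some pair with $Z_1=e$ makes $\langle U_2,w\rangle$ conditionally constant.

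Every short projected path, lifted using distinct coordinate axes, has positive probability by (A1). Changing the axis of the first step shows that $w_i=w_j$ whenever $i\equiv j\pmod D$. Thus $w=\pi^{\mathsf T}u$ for some $u\in\mathbb R^D$.

Prefixing the projected detour $0,e,0$ leaves $(Z_1,Z_2)$ unchanged and changes $\langle U_2,w\rangle$ by $-2\langle v,w\rangle$. So $\langle v,w\rangle=0$, and $\langle U_t,w\rangle=\langle Z_t,u\rangle$. The lower bound on $\Sigma$ in Lemma 5 forces $u=0$, and hence $w=0$. ∎
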